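\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\aff}{aff}
\newcommand{\cs}{C^{*}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\dn}{{\downarrow}}
\renewcommand{\labelenumi}{\textnormal{(\alph{enumi})}}

\begin{document}

\title{Primitive ideals for Fell bundles over amenable groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the primitive ideal space, with its topology, of the
$\cs$-algebra of any separable Fell bundle over an amenable locally compact
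groupoid. The description uses representations of the stabilizers of primitive
ideals of the coefficient algebra, and limits of these representations as the
stabilizer varies. Nothing is assumed about the orbits, the stabilizers or the
coefficients. In particular, the result supplies the topology missing from the
Effros--Hahn analysis of crossed products by amenable locally compact groups. We
also show that if the orbit equivalence relation is amenable, then the full and
reduced norms agree whenever they agree over each isotropy group. Finally, we
disprove the induction conjecture of Echterhoff and Williams.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

When a second countable amenable group $G$ acts on a separable $\cs$-algebra
$A$, every primitive ideal of $A\rtimes G$ is induced from the stabilizer $G_P$
of a primitive ideal $P$ of $A$. Effros and Hahn \cite{EH} conjectured this for
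commutative $A$, and Gootman and Rosenberg \cite{GR} proved it, building on work
of Sauvageot \cite{Sau}. The theorem gives a list of the primitive ideals. It
does not say when two entries of the list coincide, or what the hull-kernel
topology is, and so it does not determine the ideals of $A\rtimes G$.

The difficulty is that stabilizers jump, and the topology has been found only
under additional hypotheses. Glimm \cite{Gli} studied smooth actions on spaces,
Baggett \cite{Bag} certain group extensions, Williams \cite{Wil81} actions of
abelian groups on spaces, and Echterhoff and Emerson \cite{EE} proper actions.
For groupoids, the Effros--Hahn theorem is due to Renault \cite{Ren} and to
Ionescu and Williams \cite{IW09}. The topology was computed for some groupoids
with abelian isotropy in \cite{SW16,vWW}. The most general groupoid results we
know are those of Christensen and Neshveyev \cite{CN1,CN2}, who treat amenable
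\'etale groupoids whose isotropy groups are abelian or of local polynomial
growth; see also \cite{CN3}.

Our main result, Theorem~\ref{thm-main}, determines the topology for every Fell
bundle $\B$ over an amenable groupoid $G$. It therefore covers twisted crossed
products by amenable locally compact groups, twisted groupoid algebras, and
extensions of locally compact groups with amenable quotient. The groupoid need
not be \'etale, the coefficient algebra $A$ need not be type~I, and $\Prim A$
need not be Hausdorff. The primitive ideals are induced from irreducible
representations $\rho$ of stabilizers $G_P$ which \emph{lie over} $P$, meaning
that $\rho|_A$ is homogeneous with kernel $P$ (Theorem~\ref{thm-EH}). Given a
set $E$ of such representations, the ideal induced from $\rho$ is in the closure
of those induced from $E$ if and only if
\[
 \rho\prec\bigl\{\Ind_{H\cap G_P}^{G_P}\sigma:\ \sigma\text{ lies over }P
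 \text{ and }\bigl(H,\Ind_{H\cap G_P}^{H}\sigma\bigr)\in\overline{G\cdot E}\,\bigr\}.
\]
Here the closure is taken in Fell's space of subgroup-representation pairs
\cite{Fel64}. The idea of describing the topology by limits in that space goes
back to Glimm, Fell and Baggett, and it is also the basis of \cite{CN2}. As in
any Mackey analysis, the representation theory of subgroups is taken as given.

Our starting point is the paper \cite{SW} of Sims and Williams. They prove that
the full and reduced algebras of $\B$ agree if $G$ is measurewise amenable, or
if the orbit space is $T_0$ and the two algebras agree over each isotropy group.
Their second theorem rests on placing each irreducible representation on a
single orbit. Theorem~\ref{thm-orbit} is a substitute for that step which needs
only amenability of the orbit equivalence relation, and
Corollary~\ref{cor-metric} extends their second theorem accordingly. For crossed
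products, the weak containments in Theorem~\ref{thm-orbit} are the core of
\cite{Sau,GR,Ren}. We give a short proof for Fell bundles in which a martingale
limit replaces local cross sections. The main theorem is then obtained by
applying Theorem~\ref{thm-orbit} to the action of $G$ on its own space of closed
subgroups.

One might hope to weaken ``$\rho$ lies over $P$'' to ``$\rho|_A$ has kernel
$P$''. Echterhoff and Williams \cite{EW} conjectured that the induced ideal is
still primitive under the weaker hypothesis. Theorem~\ref{thm-EHI} shows that
this fails, even for a locally finite group acting on an AF algebra.

Sections~\ref{sec-fell} and~\ref{sec-amen} fix notation; one computation is
deferred to Appendix~\ref{app}. Section~\ref{sec-orbit} contains the reduction
to isotropy groups. We list the primitive ideals in Section~\ref{sec-stab} and
find their topology in Section~\ref{sec-top}. The counterexample is in
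Section~\ref{sec-EHI}.

Throughout, groupoids and $G$-spaces are second countable, locally compact and
Hausdorff, and groupoids carry Haar systems. Fell bundles are separable,
saturated and upper semicontinuous. Representations are nondegenerate and act on
separable Hilbert spaces. For sets $\mathcal S$ and $\mathcal T$ of
representations of a $\cs$-algebra, $\mathcal S\prec\mathcal T$ means that every
member of $\mathcal S$ vanishes on the common kernel of $\mathcal T$.

\section{Fell bundles and induced representations}\label{sec-fell}

Let $G$ be a groupoid with unit space $X$ and Haar system $\{\lambda^u\}$, and
let $\B$ be a Fell bundle over $G$ as in \cite{MW}. Its fibres are $B(\gamma)$,
and $A=\Gamma_0(X;\B)$ has fibres $A(u)=B(u)$. We write $G(u)$ for the isotropy
group at $u$ and $[u]$ for the orbit of $u$. The image of $\lambda^u$ under
inversion is the measure $\lambda_u$ on $G_u=s^{-1}(u)$. A \emph{subgroup} of
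$G$ always means a closed subgroup of some $G(u)$. The bundle restricts to closed
subgroupoids and pulls back to transformation groupoids. For any such groupoid
$K$ we keep the letter $\B$, and a \emph{representation of $K$} means a
representation of $\cs(K,\B)$.

By a \emph{functor} we mean a Borel $*$-functor $\pi$ from $\B$ to a Borel
Hilbert bundle $X*\HH$ such that $\pi(B(\gamma))\Hi(s(\gamma))$ spans a dense
subspace of $\Hi(r(\gamma))$ for every $\gamma$. Let $\mu$ be a quasi-invariant
measure, and put $\nu=\mu\circ\lambda$ and $\Delta=d\nu/d\nu^{-1}$. The
\emph{integrated form} of $(\mu,\pi)$ is the representation on $L^2(X*\HH,\mu)$
given by
\begin{equation}\label{eq-int}
 (L(f)h\mid k)=\int_G\bigl(\pi(f(\gamma))h(s(\gamma))\mid k(r(\gamma))\bigr)
 \Delta(\gamma)^{-1/2}\,d\nu(\gamma).
\end{equation}
Equivalent measures give representations that are intertwined by multiplication
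by a scalar function. Every representation of $G$ is equivalent to an integrated
form. This is \cite[Theorem~4.13]{MW}, with the density condition supplied by
\cite[\S3]{SW}. The algebras $C_0(X)$ and $A$ act as multipliers of
$\cs(G,\B)$, and in an integrated form they act fibrewise. Over a group, functors
are strongly continuous and we identify them with their integrated forms. In
particular, representations of groups can be restricted to subgroups.

Let $K$ be a closed subgroupoid of $G$ with a Haar system. Then $\Ind_K^G$ is
Rieffel induction through the completion of $\Gamma_c(s^{-1}(K^{(0)});\B)$. The
left action is by convolution, and the inner product is
\begin{equation}\label{eq-ip}
 \langle f,f'\rangle(t)=\int_G f(\gamma)^*f'(\gamma t)\,d\lambda_{r(t)}(\gamma)
 \qquad(t\in K).
\end{equation}
Induction preserves weak containment and direct integrals, and it can be
performed in stages; see \cite{SWeq,IW15}. If $G$ is transitive and $K=G(u)$,
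then the module is an imprimitivity bimodule by the equivalence theorem of
\cite{MW} (compare \cite[Lemma~8]{SW}). In that case induction also reflects weak
containment and preserves irreducibility.

Let $\sigma$ be a representation of a subgroup $H\subset G(u)$ and let
$\gamma\in G_u$. The \emph{conjugate} $\gamma\cdot\sigma$ is the representation
of $\gamma H\gamma^{-1}$ on $B(\gamma)\otimes_{A(u)}\Hi_\sigma$ given by
\begin{equation}\label{eq-conj}
 \bigl((\gamma\cdot\sigma)(b)(b_1\otimes v)\mid b_2\otimes w\bigr)
 =\bigl(\sigma(b_2^*bb_1)v\mid w\bigr).
\end{equation}
Conjugation preserves weak containment, and it commutes with restriction and
induction between subgroups. Moreover $\sigma$ and $\gamma\cdot\sigma$ induce
equivalent representations of $G$. If $\pi$ is a functor, then
$b\otimes v\mapsto\pi(b)v$ identifies $\gamma\cdot(\pi|_H)$ with
$\pi|_{\gamma H\gamma^{-1}}$.

For a $G$-space $Y$, we write elements of $G\ltimes Y$ as pairs $(y,\gamma)$ with
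range $y$ and source $\gamma^{-1}y$. Convolution gives a nondegenerate
homomorphism $\cs(G,\B)\to M(\cs(G\ltimes Y,\B))$. It takes values in
$\cs(G\ltimes Y,\B)$ when $Y\to X$ is proper. So every representation $L$ of
$G\ltimes Y$ has an \emph{underlying representation} $L\dn G$, and
$L\mapsto L\dn G$ preserves weak containment. If $y$ lies above $u$, then the
source fibre of $G\ltimes Y$ at $y$ is a copy of $G_u$. Hence for a subgroup $H$
fixing $y$, formula \eqref{eq-ip} gives
\begin{equation}\label{eq-down}
 \bigl(\Ind_H^{G\ltimes Y}\sigma\bigr)\dn G=\Ind_H^G\sigma .
\end{equation}
We write $Y*T$ for the fibre product over $X$ of two $G$-spaces. Then
$G\ltimes(Y*T)$ is a transformation groupoid of both $G\ltimes Y$ and
$G\ltimes T$, so the same notation applies.

Fix a strictly positive Borel function $g$ on $G$ with $\int g\,d\lambda^u=1$ for
all $u$, and put $\alpha_u=s_*(g\lambda^u)$. This is a probability measure on
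$[u]$. By left invariance, its class depends only on $[u]$. We prove the
following form of Mackey's imprimitivity theorem in Appendix~\ref{app}.

\begin{lemma}\label{lem-orbit}
Let $u\in X$.
\begin{enumerate}
\item The measure $\alpha_u$ is quasi-invariant. It is equivalent to a
$\sigma$-finite measure for which $\Delta$ can be taken to be a homomorphism on
$G|_{[u]}$ that restricts to the modular function of each isotropy group.
\item If $\pi$ is a functor, then the integrated form $L_u$ of $(\alpha_u,\pi)$
is equivalent to $\Ind_{G(u)}^G(\pi|_{G(u)})$.
\item Every representation of $G(u)$ is equivalent to $\pi|_{G(u)}$ for some
functor $\pi$.
\end{enumerate}
\end{lemma}

We call the $L_u$ the \emph{orbit representations} of $\pi$.

\section{Amenable orbit relations}\label{sec-amen}

The \emph{Hellinger affinity} of probability measures $m$ and $m'$ on $X$ is
\[
 \aff(m,m')=\int\Bigl(\frac{dm}{d\kappa}\,\frac{dm'}{d\kappa}\Bigr)^{1/2}d\kappa ,
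\]
where $\kappa$ is any finite measure dominating both. It satisfies
$1-\frac12\|m-m'\|\le\aff(m,m')\le1$. Fix a refining sequence of finite Borel
partitions $\mathcal P_n$ of $X$ that generates the Borel sets. Martingale
convergence with respect to $m+m'$ gives
\begin{equation}\label{eq-mart}
 \aff(m,m')=\lim_n\sum_{S\in\mathcal P_n}m(S)^{1/2}m'(S)^{1/2},
\end{equation}
and each of these sums lies in $[0,1]$.

An \emph{orbital family} is a Borel family $m=(m_x)_{x\in X}$ of probability
measures with $m_x\ll\alpha_x$. We say that the orbit relation is \emph{amenable
for} a quasi-invariant measure $\mu$ if there are orbital families $m^n$ such
that
\[
 \aff\bigl(m^n_{r(\gamma)},m^n_{s(\gamma)}\bigr)\to1
 \quad\text{for $\nu$-almost every $\gamma$.}
\]
This is Reiter's condition for the measured equivalence relation. It holds if
$(G,\lambda,\mu)$ is amenable: push the approximately invariant densities of
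\cite[Proposition~3.2.14]{AR} forward by $s$, and pass to a subsequence. It also
holds if the orbit space is $T_0$, whatever the isotropy. Indeed the orbit space
is then countably separated \cite[Theorem~2.1]{Ram}. So on an invariant conull
set there is a Borel map $q$ selecting one point from each orbit, and we can take
$m_x=\alpha_{q(x)}$.

By an \emph{amenable} groupoid we mean a topologically amenable one; see
\cite{Kra} for the comparison with measurewise amenability. If $G$ is amenable,
then so are its subgroups and all the groupoids $G\ltimes Y$, and these are
amenable for every quasi-invariant measure \cite{AR}.

\section{Reduction to the isotropy groups}\label{sec-orbit}

Our first theorem compares a representation with its orbit representations.

\begin{thm}\label{thm-orbit}
Let $L$ be the integrated form of $(\mu,\pi)$, and let $L_u$ be the orbit
representations of $\pi$.
\begin{enumerate}
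\item We have $L_u\prec L$ for $\mu$-almost every $u$.
\item If the orbit relation is amenable for $\mu$, then
$L\prec\{L_u:u\in X_0\}$ for every conull set $X_0\subset X$.
\item If, in addition to the hypothesis of \textup{(b)}, $L$ is irreducible, then
for almost every $u$ the restriction of $L_u$ to every ideal
$J\not\subset\ker L$ is nondegenerate.
\end{enumerate}
\end{thm}

Following Sauvageot \cite{Sau}, we assemble the $L_u$ into one representation.
Let $G$ act on the first coordinate of $X\times X$, and put
$M=\int\delta_x\times\alpha_x\,d\mu(x)$. We pull $\pi$ back to
$G\ltimes(X\times X)$, so that the Hilbert space at $(x,y)$ is $\Hi(x)$. For
$h\in L^2(X*\HH,\mu)$ and an orbital family $m$, put
\[
 h_m(x,y)=\Bigl(\frac{dm_x}{d\alpha_x}(y)\Bigr)^{1/2}h(x),
\]
using a jointly Borel version of the derivative. Then $\|h_m\|=\|h\|$.

\begin{lemma}\label{lem-aux}
The measure $M$ is quasi-invariant. The representation $L'$ of $G$ underlying the
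integrated form of $(M,\pi)$ is equivalent, through multiplication by a scalar
function, to $\int^\oplus L_y\,d\mu(y)$. Moreover
\begin{multline}\label{eq-aux}
 (L'(f)h_m\mid k_m)\\
 =\int_G\aff(m_{r(\gamma)},m_{s(\gamma)})
 \bigl(\pi(f(\gamma))h(s(\gamma))\mid k(r(\gamma))\bigr)
 \Delta(\gamma)^{-1/2}\,d\nu(\gamma).
\end{multline}
\end{lemma}

\begin{proof}
Identify $G\ltimes(X\times X)$ with $G\times X$. The measure induced by $M$ is
$d\alpha_{r(\gamma)}(y)\,d\nu(\gamma)$, and its image under inversion is
$d\alpha_{s(\gamma)}(y)\,d\nu^{-1}(\gamma)$. These are equivalent, with
derivative
$\Delta(\gamma)\,(d\alpha_{r(\gamma)}/d\alpha_{s(\gamma)})(y)$.
Substituting this in \eqref{eq-int} and integrating over $y$ gives
\eqref{eq-aux}.

The measure $M$ is the image of $g\nu$ under $(r,s)$. Since $\nu$ is equivalent
to $\nu^{-1}$, it follows that $M$ is equivalent to its flip
$M'=\int\alpha_y\times\delta_y\,d\mu(y)$. The measure induced by $M'$ on
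$G\times X$ is $\int(\alpha_y\circ\lambda)\times\delta_y\,d\mu(y)$. So with $M'$
in place of $M$, formula \eqref{eq-int} defines $\int^\oplus L_y\,d\mu(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-orbit}]
(a) For a Borel set $S$ put $\phi_S(x)=\alpha_x(S)^{1/2}$. By \eqref{eq-mart},
\eqref{eq-aux} and dominated convergence,
\[
 (L'(f)h_\alpha\mid h_\alpha)=\lim_n\sum_{S\in\mathcal P_n}(L(f)\phi_Sh\mid\phi_Sh)
 \qquad(f\in\Gamma_c(G;\B)).
\]
Since $\sum_{S\in\mathcal P_n}\phi_S^2=1$, all these positive functionals have
norm $\|h\|^2$. Hence the formula extends to $\cs(G,\B)$. Let $a\in\ker L$.
Applying the formula to $a^*a$ gives $L'(a)h_\alpha=0$ for all $h$. Now $L'$
commutes with multiplication by bounded Borel functions $\psi$ of $y$, and the
vectors $(x,y)\mapsto\psi(y)h(x)$ are total. So $L'(a)=0$, and hence $L_y(a)=0$
for almost every $y$. As $\ker L$ is separable, (a) follows.

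(b) Let $m^n$ witness amenability. By \eqref{eq-aux} and the same density
argument, $(L'(a)h_{m^n}\mid h_{m^n})\to(L(a)h\mid h)$ for all $a$ and $h$. If
$L_u(a)=0$ for all $u\in X_0$, then $L'(a)=0$, and so $L(a)=0$.

(c) The primitive ideal space is second countable, so it suffices to treat one
ideal $J\not\subset\ker L$. Let $p$ be the projection onto the essential subspace
of $L'(J)$. It is nonzero by the proof of (b). It is central in the von Neumann
algebra generated by $L'$, so it commutes with multiplication by functions of $x$
and by functions of $y$. Hence it is a field of projections $p(x,y)$ on $\Hi(x)$.

For $y$ in a conull set $X_1$, the field $p(\cdot,y)$ is the essential projection
of $L_y(J)$. If $y,y'\in X_1$ lie in the same orbit, then $L_y$ and $L_{y'}$ are
intertwined by a scalar function. So $p(x,y)=p(x,y')$ for $\alpha_y$-almost every
$x$. Because $M\sim M'$, the measures
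\[
 d\alpha_y(y')\,d\alpha_y(x)\,d\mu(y)\quad\text{and}\quad
 d\alpha_x(y')\,d\alpha_x(y)\,d\mu(x)
\]
are equivalent, and almost every triple has $y,y'\in X_1$. Thus $p(x,y)=p_0(x)$
almost everywhere, for a Borel field of projections $p_0$.

Apply \eqref{eq-aux} to the equation
$((pL'(f)-L'(f)p)h_\alpha\mid k_\alpha)=0$. We may multiply $f$ by any function
in $C_c(G)$, and $\aff(\alpha_{r(\gamma)},\alpha_{s(\gamma)})>0$. Therefore
\[
 \bigl(\bigl[p_0(r(\gamma))\pi(f(\gamma))-\pi(f(\gamma))p_0(s(\gamma))\bigr]
 h(s(\gamma))\mid k(r(\gamma))\bigr)=0
\]
almost everywhere. By \eqref{eq-int}, $p_0$ commutes with $L$. Since $L$ is
irreducible and $p_0\ne0$, we get $p_0=1$.
\end{proof}

We can now replace the $T_0$ hypothesis of \cite[Theorem~7]{SW} by amenability of
the orbit relation.

\begin{cor}\label{cor-metric}
Suppose that the orbit relation of $G$ is amenable for every quasi-invariant
measure, and that $\cs(G(u),\B)=\cs_r(G(u),\B)$ for every $u\in X$. Then
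$\cs(G,\B)=\cs_r(G,\B)$.
\end{cor}

\begin{proof}
Let $L$ be the integrated form of $(\mu,\pi)$, and let $\theta_u$ be a faithful
representation of $A(u)$. By hypothesis
$\pi|_{G(u)}\prec\Ind_{\{u\}}^{G(u)}\theta_u$. So
$L_u\prec\Ind_{\{u\}}^G\theta_u$, which is a regular representation. Now apply
Theorem~\ref{thm-orbit}(b).
\end{proof}

\section{Stabilizers of primitive ideals}\label{sec-stab}

The set $\Prim A$ is the disjoint union of the sets $\Prim A(u)$. The Rieffel
correspondences of the bimodules $B(\gamma)$ define a continuous action of $G$ on
$\Prim A$ \cite[Proposition~2.2]{IW12}. Let $G_P$ denote the stabilizer of $P$.

We shall use a Hausdorff model for this action. Let $Z$ be the set of pairs
$(u,C)$, where $u\in X$ and $C$ is a closed subset of $\Prim A(u)$. The closed
subsets of $\Prim A$ form a compact metrizable space in Fell's topology
\cite{Fel62}. A sequence $C_n$ converges to $C$ exactly when every point of $C$
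is a limit of points of the $C_n$ and every subsequential limit of such points is
in $C$. It follows that $Z$ is locally compact Hausdorff and that $G$ acts
continuously on it. The map $P\mapsto(u,\overline{\{P\}})$ is an equivariant
Borel injection of the standard Borel space $\Prim A$ into $Z$. In particular
each $G_P$ is closed.

Let $P\in\Prim A(u)$. A representation $\sigma$ of a subgroup of $G_P$ \emph{lies
over} $P$ if $\sigma(P)=0$ and $\sigma|_I$ is nondegenerate for every ideal
$I\not\subset P$ of $A(u)$. This can be tested on countably many ideals, so it
passes to almost every component of a direct integral.

\begin{thm}\label{thm-EH}
Let $\B$ be a Fell bundle over an amenable groupoid $G$. If $\rho$ is an
irreducible representation of $G_P$ lying over $P$, then $\Ind_{G_P}^G\rho$ is
irreducible. Every primitive ideal of $\cs(G,\B)$ is the kernel of a
representation of this form.
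\end{thm}

The first assertion is known \cite{Sau,EW,IW15} and does not need amenability. We
recover it from two lemmas that are also needed in the next section.

A representation $\theta$ of $A$ has a unique projection-valued measure $e$ on
$\Prim A$ such that, for each ideal $I$, the projection $e(\{P:I\not\subset P\})$
is the essential projection of $\theta(I)$; see \cite{Gli} or
\cite[Appendix~G]{Wil07}. The representation lies over $P$ exactly when $e$ is
concentrated at $P$. If $L$ is a representation of $G\ltimes Y$, we write $e_L$
for the measure of the associated representation of $A$. Its values lie in the
von Neumann algebra generated by $L$.

Suppose that $L$ is the integrated form of $(\mu,\pi)$. Then
$e_L=\int^\oplus e_y\,d\mu(y)$, where $e_y$ is the measure of the representation
of $A$ on $\Hi(y)$. For $b\in B(\gamma)$ and Borel $S\subset\Prim A(s(\gamma))$,
we have
\begin{equation}\label{eq-cov}
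 \pi(y,b)\,e_{\gamma^{-1}y}(S)=e_y(\gamma S)\,\pi(y,b).
\end{equation}
For open $S$ this follows from $B(\gamma)I=(\gamma I)B(\gamma)$ and the adjoint
identity, and the monotone class theorem gives the general case. In particular,
$e_L(S)$ commutes with $L$ whenever $S\subset\Prim A$ is invariant.

\begin{lemma}\label{lem-lift}
Let $Y$ and $T$ be $G$-spaces. Let $S\subset\Prim A$ be an invariant Borel set
and $\iota:S\to T$ an equivariant Borel injection. Let $L$ be a representation of
$G\ltimes Y$ with $e_L(S)=1$. Then there is a unique representation $L^\sharp$ of
$G\ltimes(Y*T)$ such that
\begin{equation}\label{eq-lift}
 L^\sharp(\phi f)=\Bigl(\int_S\phi\circ\iota\,de_L\Bigr)L(f)
 \qquad\bigl(\phi\in C_c(T),\ f\in\Gamma_c(G\ltimes Y;\B)\bigr),
\end{equation}
where $(\phi f)(y,t,\gamma)=\phi(t)f(y,\gamma)$. It satisfies
$L^\sharp\dn(G\ltimes Y)=L$ and has the same commutant as $L$. In any
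disintegration of $L^\sharp$, almost every unit has the form $(y,\iota(P))$ and
carries a representation of $A$ lying over $P$.
\end{lemma}

\begin{proof}
Write $L$ as the integrated form of $(\mu,\pi)$, and let $T_u$ be the fibre of
$T$ over $u$. For each $(y,\gamma)$, consider the map
\[
 \phi\otimes b\mapsto\Bigl(\int_S\phi\circ\iota\,de_y\Bigr)\pi(y,b).
\]
By \eqref{eq-cov}, these maps respect products and adjoints. Over a unit the map
comes from commuting $*$-homomorphisms of $C_0(T_u)$ and $A(u)$, so it is
contractive. The $\cs$-identity then shows that each map extends to a contraction
on $C_0(T_{r(\gamma)},B(\gamma))$.

For $F\in\Gamma_c(G\ltimes(Y*T);\B)$, use the image of $F(y,\cdot,\gamma)$ in
place of $\pi(f(y,\gamma))$ in \eqref{eq-int}. The integrand is Borel, because
$F$ is a uniform limit of sums of sections $\phi f$ supported in one compact set.
We obtain a $*$-representation which is continuous in the inductive limit
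topology and satisfies \eqref{eq-lift}. The same density gives uniqueness.
Letting $\phi$ increase to $1$ shows that $L^\sharp$ is nondegenerate with
underlying representation $L$. The commutants agree because $e_L$ takes values in
the von Neumann algebra generated by $L$.

Now disintegrate $L^\sharp$. By \eqref{eq-lift}, $e_L(U)$ is multiplication by
the indicator function of $\{(y,t):t\in\iota(U\cap S)\}$. For
$U=\{P:I\not\subset P\}$, it is also the direct integral of the essential
projections of $I$ in the fibres. Comparing the two descriptions for a countable
base of open sets $U$ gives the last assertion.
\end{proof}

For $P\in\Prim A(u)$ let $O_P=G_u/G_P$, with the quotient topology. This is a
locally compact Hausdorff $G$-space, and $\gamma G_P\mapsto\gamma P$ is a Borel
isomorphism onto the Borel set $G\cdot P$. So Lemma~\ref{lem-lift} applies with
$S=G\cdot P$ and $T=O_P$. The groupoid $G\ltimes O_P$ is transitive with isotropy
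group $G_P$, even when $G\cdot P$ is not locally closed.

\begin{lemma}\label{lem-trans}
Let $\rho$ be a representation of $G_P$ lying over $P$, and put
$L=\Ind_{G_P}^G\rho$. Then $e_L(G\cdot P)=1$, and the lift of $L$ to
$G\ltimes O_P$ is $\Ind_{G_P}^{G\ltimes O_P}\rho$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem-orbit} to write $\Ind_{G_P}^{G\ltimes O_P}\rho$ as an orbit
representation. Its underlying representation is $L$, by \eqref{eq-down}. By
\eqref{eq-cov}, the representation of $A$ in the fibre at $\gamma G_P$ lies over
$\gamma P$. Hence $e_L(U)$ is multiplication by the indicator function of
$\{\gamma G_P:\gamma P\in U\}$, and \eqref{eq-lift} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-EH}]
If $\rho$ is irreducible, then so is $\Ind_{G_P}^{G\ltimes O_P}\rho$. By
Lemmas~\ref{lem-lift} and~\ref{lem-trans} it has the same commutant as
$\Ind_{G_P}^G\rho$. This proves the first assertion.

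Now let $L$ be an irreducible representation of $G$. Lift it to an irreducible
representation $L^\sharp$ of $G\ltimes Z$, and apply Theorem~\ref{thm-orbit} to a
disintegration of $L^\sharp$. Choose a unit with nonzero fibre outside the
exceptional null sets of that theorem and of Lemma~\ref{lem-lift}. We obtain
$P\in\Prim A$ and a nonzero representation $\tau$ of $G_P$ lying over $P$ such
that $\Ind_{G_P}^{G\ltimes Z}\tau$ vanishes on $\ker L^\sharp$ and is
nondegenerate on every ideal not contained in $\ker L^\sharp$.

Decompose $\tau$ as a direct integral of irreducible representations. The
properties just listed amount to countably many conditions, each of which passes
to almost every component. So some irreducible $\rho$ lying over $P$ has
$\ker\Ind_{G_P}^{G\ltimes Z}\rho=\ker L^\sharp$. Passing to underlying
representations gives $\ker\Ind_{G_P}^G\rho=\ker L$.
\end{proof}

\section{The topology of the primitive ideal space}\label{sec-top}

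Let $\Sigma$ be the set of subgroups of $G$ with Fell's topology. It is a
$G$-space under conjugation, and $\Sigma\to X$ is proper. Put
\[
 \GG=G\ltimes\Sigma\quad\text{and}\quad\NN=\{(H,t)\in\GG:t\in H\}.
\]
Then $\NN$ is a closed group bundle in $\GG$, and it has a Haar system
$\{\beta^H\}$. For these facts see \cite[\S1]{Ren}. The isotropy group of $\GG$
at $H\subset G(u)$ is the normalizer $K_H$ of $H$ in $G(u)$.

The \emph{subgroup algebra} is $D=\cs(\NN,\B)$. It is a $C_0(\Sigma)$-algebra
with fibres $\cs(H,\B)$ \cite[Corollary~10]{SW}. So a subgroup $H$ and a
representation $\sigma$ of $H$ give a representation $(H,\sigma)$ of $D$. The
spectrum $\widehat D$ consists of the pairs with $\sigma$ irreducible. For the
trivial line bundle over a group, this is the space of Fell \cite{Fel64}, who
described its topology by convergence of subgroups and of matrix coefficients. We
put $\gamma\cdot(H,\sigma)=(\gamma H\gamma^{-1},\gamma\cdot\sigma)$.

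Let $\MM\subset\widehat D$ be the set of pairs $(G_P,\rho)$, where $P\in\Prim A$
and $\rho$ is irreducible and lies over $P$. For $E\subset\MM$ and
$P\in\Prim A(u)$, let $E_P$ be the set of all representations
$\Ind_{H\cap G_P}^{G_P}\sigma$ such that $H$ is a subgroup of $G(u)$, the
representation $\sigma$ of $H\cap G_P$ is irreducible and lies over $P$, and
\begin{equation}\label{eq-limit}
 \bigl(H,\Ind_{H\cap G_P}^{H}\sigma\bigr)\in\overline{G\cdot E}\subset\widehat D .
\end{equation}
The representation in \eqref{eq-limit} is irreducible by the first assertion of
Theorem~\ref{thm-EH}, applied to the group $H$.

\begin{thm}\label{thm-main}
Let $\B$ be a separable Fell bundle over an amenable, second countable, locally
compact Hausdorff groupoid $G$ with a Haar system. Then
\[
 \Phi:\MM\to\Prim\cs(G,\B),\qquad\Phi(G_P,\rho)=\ker\Ind_{G_P}^G\rho,
\]
is surjective. For every $E\subset\MM$ and $(G_P,\rho)\in\MM$,
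\[
 \Phi(G_P,\rho)\in\overline{\Phi(E)}\quad\Longleftrightarrow\quad\rho\prec E_P .
\]
Thus the condition on the right defines the closure operation of a topology on
$\MM$, and $\Prim\cs(G,\B)$ is the $T_0$ quotient of that space.
\end{thm}

The idea of the proof is to extend representations from $G$ to $\GG$. There the
varying subgroups form the normal subgroup bundle $\NN$, and restriction to $\NN$
preserves weak containment. We first need bundle versions of two facts about
groups, due to Greenleaf \cite{Gre} and Fell \cite{Fel64}.

\begin{lemma}\label{lem-group}
Let $N\subset K$ be subgroups of $G$, with $K$ amenable.
\begin{enumerate}
\item If $\tau$ is a representation of $K$, then $\tau\prec\Ind_N^K(\tau|_N)$.
\item If $\tau$ is a representation of $N$ and $H$ is a normal subgroup of $K$,
then $(\Ind_N^K\tau)|_H$ is weakly equivalent to
$\{k\cdot\Ind_{H\cap N}^H(\tau|_{H\cap N}):k\in K\}$.
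\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be a functor over $K\ltimes(K/N)$ and $\mu$ a quasi-invariant measure on
$K/N$. By Lemma~\ref{lem-orbit} and \eqref{eq-down}, $\Ind_N^K(\pi|_N)$ acts on
square-integrable sections by
\begin{equation}\label{eq-mackey}
 (b\xi)(x)=\Bigl(\frac{dk_*\mu}{d\mu}(x)\Bigr)^{1/2}\pi(x,b)\xi(k^{-1}x)
 \qquad(b\in B(k)).
\end{equation}

(a) Take $\pi(x,b)=\tau(b)$. Then \eqref{eq-mackey} is the tensor product of
$\tau$ with the quasi-regular representation on $L^2(K/N)$. Since $K$ is
amenable, there are unit vectors $\xi_n\in L^2(K/N)$ that are asymptotically
invariant, uniformly on compact sets. The vector functional of $v\otimes\xi_n$
converges to that of $v$.

(b) Choose $\pi$ with $\pi|_N\cong\tau$. By \eqref{eq-mackey},
$(\Ind_N^K\tau)|_H$ underlies the integrated form of the restriction of
$(\mu,\pi)$ to $H\ltimes(K/N)$. The isotropy group of this groupoid at $kN$ is
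$k(H\cap N)k^{-1}$. So the orbit representation at $kN$ has underlying
representation $k\cdot\Ind_{H\cap N}^H(\tau|_{H\cap N})$.
Theorem~\ref{thm-orbit}(b) gives one weak containment.
Theorem~\ref{thm-orbit}(a) gives the other for almost every $k$. It then holds
for every $k$, because $(\Ind_N^K\tau)|_H$ is equivalent to each of its
$K$-conjugates.
\end{proof}

\begin{lemma}\label{lem-res}
Suppose that $G$ is amenable. Let $H,H_i\in\Sigma$, and let $\tau$ and $\tau_i$
be representations of $K_H$ and $K_{H_i}$. If
$\Ind_{K_H}^{\GG}\tau\prec\{\Ind_{K_{H_i}}^{\GG}\tau_i\}_i$, then
\[
 (H,\tau|_H)\prec\bigcup_iG\cdot(H_i,\tau_i|_{H_i})
\]
as representations of $D$.
\end{lemma}

\begin{proof}
For $\varphi\in\Gamma_c(\NN;\B)$ and $f\in\Gamma_c(\GG;\B)$, define
$\varphi\cdot f\in\Gamma_c(\GG;\B)$ by
\[
 (\varphi\cdot f)(H',\gamma)=\int_{H'}\varphi(H',t)f(H',t^{-1}\gamma)\,d\beta^{H'}(t).
\]
Let $R$ be an orbit representation of a functor $\pi$ over $\GG$, realized with
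the measure of Lemma~\ref{lem-orbit}(a). Let $\Pi_R$ be the representation of $D$
on the same space that acts by $(H',\pi|_{H'})$ in the fibre at $H'$. The modular
function of $K_{H'}$ restricts to that of its normal subgroup $H'$. So left
invariance of the Haar system gives
\begin{align*}
 \bigl(\Pi_R(\varphi)R(f)h\bigr)(H')
 &=\iint\pi\bigl(\varphi(H',t)f(H',\gamma)\bigr)h(\gamma^{-1}H'\gamma)\,
 \Delta(H',t\gamma)^{-1/2}\,d\lambda(\gamma)\,d\beta^{H'}(t)\\
 &=\bigl(R(\varphi\cdot f)h\bigr)(H').
\end{align*}
By Theorem~\ref{thm-orbit}(b), orbit representations determine the norm of
$\cs(\GG,\B)$. Hence $\|\varphi\cdot f\|\le\|\varphi\|\,\|f\|$. The product
therefore extends by continuity, and
\begin{equation}\label{eq-mult}
 \Pi_R(d)R(a)=R(d\cdot a)\qquad\bigl(d\in D,\ a\in\cs(\GG,\B)\bigr).
\end{equation}

Realize the induced representations in the statement as orbit representations $R$
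and $R_i$. Suppose that $d\in D$ is annihilated by all conjugates of all the
$(H_i,\tau_i|_{H_i})$. Then $\Pi_{R_i}(d)=0$ for every $i$. By \eqref{eq-mult},
$d\cdot a$ lies in every $\ker R_i$, and hence in $\ker R$, for all $a$. So
$\Pi_R(d)=0$. Put $\sigma=\tau|_H$ and let $u$ be the unit of $H$. We have shown
that $\gamma\cdot(H,\sigma)$ annihilates $d$ for $\lambda_u$-almost every
$\gamma\in G_u$.

It remains to pass to $\gamma=u$. Fix $f_1,f_2\in\Gamma_c(G_u;\B)$ and vectors
$v,w\in\Hi_\sigma$. For $\varphi\in\Gamma_c(\NN;\B)$, formula \eqref{eq-conj}
shows that the coefficient of $(\gamma\cdot(H,\sigma))(\varphi)$ at
$f_1(\gamma)\otimes v$ and $f_2(\gamma)\otimes w$ is
\[
 \kappa(\gamma)\int_H\Bigl(\sigma\bigl(f_2(\gamma)^*
 \varphi(\gamma H\gamma^{-1},\gamma t\gamma^{-1})f_1(\gamma)\bigr)v\Bigm|w\Bigr)
 \Delta_H(t)^{-1/2}\,d\beta^H(t).
\]
Here $\kappa(\gamma)$ is the ratio of $\beta^{\gamma H\gamma^{-1}}$ to the
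conjugate of $\beta^H$. It is continuous because $\beta$ is a Haar system. So the
coefficient is continuous in $\gamma$. By uniform approximation the same is true
with $d$ in place of $\varphi$. That continuous function vanishes almost
everywhere and $\lambda_u$ has full support, so it vanishes at $u$. Hence
$(H,\sigma)$ annihilates $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Surjectivity is Theorem~\ref{thm-EH}, and the last sentence of the theorem follows
from the equivalence. Write $\Ind^GE$ and $\Ind^{\GG}E$ for the sets of
representations induced from the members of $E$. For the second set, the group
$H$ of a pair $(H,\sigma)$ is regarded as the fibre of $\NN$ at the unit $H$. Put
$L=\Ind_{G_P}^G\rho$. We must show that $L\prec\Ind^GE$ if and only if
$\rho\prec E_P$.

Suppose that $\rho\prec E_P$. By \eqref{eq-ip} and \eqref{eq-down},
\[
 \bigl(\Ind_{\NN}^{\GG}(H,\sigma)\bigr)\dn G=\Ind_H^G\sigma .
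\]
So $(H,\sigma)\mapsto\Ind_H^G\sigma$ preserves weak containment, and it is
constant on conjugacy classes. If $H$ and $\sigma$ satisfy \eqref{eq-limit}, then
induction in stages gives
\[
 \Ind_{G_P}^G\Ind_{H\cap G_P}^{G_P}\sigma\cong
 \Ind_H^G\Ind_{H\cap G_P}^H\sigma\prec\Ind^GE .
\]
Hence $L\prec\Ind^GE$.

Conversely, suppose that $L\prec\Ind^GE$.

\emph{Step 1: extending $L$.} Let $I$ be the common kernel of $\Ind^{\GG}E$.
Since $\Sigma\to X$ is proper, $\cs(G,\B)$ maps into $\cs(\GG,\B)/I$. By
\eqref{eq-down}, $L$ factors through the image. An irreducible representation of
a subalgebra is contained in the restriction of an irreducible representation of
the whole algebra \cite[2.10.2]{Dix}. So there is an irreducible representation
$R$ of $\GG$ with
\[
 R\prec\Ind^{\GG}E\quad\text{and}\quad L\subset R\dn G .
\]
The projection $e_R(G\cdot P)$ commutes with $R$, and it is nonzero by
Lemma~\ref{lem-trans}. Hence it equals $1$, and Lemma~\ref{lem-lift} lifts $R$ to
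a representation $R^\sharp$ of
\[
 \GG'=G\ltimes(\Sigma*O_P).
\]
The measure $e_L$ is the restriction of $e_R$ to the space of $L$. So
\eqref{eq-lift} and Lemma~\ref{lem-trans} give
\begin{equation}\label{eq-sub}
 \Ind_{G_P}^{G\ltimes O_P}\rho\subset R^\sharp\dn(G\ltimes O_P).
\end{equation}

\emph{Step 2: decomposing the extension.} Disintegrate $R^\sharp$. Call a unit
$(H,\gamma G_P)$ \emph{good} if its orbit representation is weakly contained in
$R^\sharp$ and its representation of $A$ lies over $\gamma P$. The set of good
units is invariant. It is conull by Theorem~\ref{thm-orbit}(a) and
Lemma~\ref{lem-lift}. Every orbit of $\GG'$ contains a unit $(H,G_P)$ with
$H\subset G(u)$, and the isotropy group there is $N_H=K_H\cap G_P$.

Let $\mathcal F$ be the set of $H$ for which $(H,G_P)$ is good. For
$H\in\mathcal F$, let $\tau_H$ be the representation of $N_H$ in the fibre at that
unit. It lies over $P$. By Theorem~\ref{thm-orbit}(b),
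\begin{equation}\label{eq-equiv}
 R^\sharp\text{ is weakly equivalent to }
 \{\Ind_{N_H}^{\GG'}\tau_H:H\in\mathcal F\}.
\end{equation}
Note that $H\cap N_H=H\cap G_P$, and put $\sigma_H=\tau_H|_{H\cap G_P}$.

\emph{Step 3: passing to $G\ltimes O_P$.} From \eqref{eq-sub}, \eqref{eq-equiv}
and \eqref{eq-down} we get
\[
 \Ind_{G_P}^{G\ltimes O_P}\rho\prec
 \{\Ind_{G_P}^{G\ltimes O_P}\Ind_{N_H}^{G_P}\tau_H:H\in\mathcal F\}.
\]
Since $G\ltimes O_P$ is transitive, the outer induction can be cancelled. By
Lemma~\ref{lem-group}(a), $\tau_H\prec\Ind_{H\cap G_P}^{N_H}\sigma_H$. Therefore
\begin{equation}\label{eq-one}
 \rho\prec\{\Ind_{H\cap G_P}^{G_P}\sigma_H:H\in\mathcal F\}.
\end{equation}

\emph{Step 4: passing to $\GG$.} For $H\in\mathcal F$, \eqref{eq-equiv} and
\eqref{eq-down} also give
\[
 \Ind_{K_H}^{\GG}\Ind_{N_H}^{K_H}\tau_H\prec R\prec
 \{\Ind_{K_{H'}}^{\GG}\Ind_{H'}^{K_{H'}}\rho':(H',\rho')\in E\}.
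\]
By Lemma~\ref{lem-group}(b), $(\Ind_{H'}^{K_{H'}}\rho')|_{H'}$ is weakly
contained in the set of $K_{H'}$-conjugates of $\rho'$. So Lemma~\ref{lem-res}
yields
\[
 \bigl(H,(\Ind_{N_H}^{K_H}\tau_H)|_H\bigr)\prec G\cdot E .
\]
The other containment in Lemma~\ref{lem-group}(b) now gives
\begin{equation}\label{eq-two}
 \bigl(H,\Ind_{H\cap G_P}^H\sigma_H\bigr)\prec G\cdot E .
\end{equation}

Finally, decompose each $\sigma_H$ into irreducible representations. Almost every
component lies over $P$. Since the common kernel of $G\cdot E$ in $D$ is
separable, \eqref{eq-two} shows that almost every component satisfies
\eqref{eq-limit}. The representation $\sigma_H$ is weakly contained in the set of
these components, so \eqref{eq-one} gives $\rho\prec E_P$.
\end{proof}

For a line bundle we have $\Prim A=X$ and $G_P=G(u)$, and lying over $P$ is
automatic. This case covers twisted groupoid algebras and the crossed products
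$C_0(X)\rtimes K$ of all amenable actions of locally compact groups.

\begin{cor}\label{cor-line}
Let $\B$ be a Fell line bundle over an amenable groupoid $G$, let $E\subset\MM$,
and let $\rho$ be an irreducible representation of $G(u)$. Then
$\Phi(G(u),\rho)\in\overline{\Phi(E)}$ if and only if
\[
 \rho\prec\{\Ind_H^{G(u)}\sigma:(H,\sigma)\in\overline{G\cdot E},\ H\subset G(u)\}.
\]
\end{cor}

With abelian isotropy a single subgroup suffices. The next result extends the
descriptions in \cite{Wil81,SW16,vWW,CN1} to all amenable groupoids with abelian
isotropy.

\begin{cor}
Let $G$ be amenable with abelian isotropy groups, and let $\B$ be the trivial line
bundle. Let $E\subset\MM$ and let $\chi$ be a character of $G(u)$. Then
$\Phi(G(u),\chi)\in\overline{\Phi(E)}$ if and only if there are
$(G(u_n),\chi_n)\in G\cdot E$ and a subgroup $H\subset G(u)$ such that
$G(u_n)\to H$ in $\Sigma$, and $\chi_n(t_n)\to\chi(t)$ whenever $t_n\in G(u_n)$
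converge to $t\in H$.
\end{cor}

\begin{proof}
Here $D$ is commutative. By \cite[Proposition~3.3]{MRW}, the stated condition says
that $(G(u_n),\chi_n)\to(H,\chi|_H)$ in $\widehat D$. Let $C$ be the set of
characters $\chi'$ of $G(u)$ with $(H,\chi'|_H)\in\overline{G\cdot E}$ for some
$H\subset G(u)$. The subgroups of $G(u)$ form a compact space, and
$(H,\chi')\mapsto(H,\chi'|_H)$ is continuous. So $C$ is closed. The support of
$\Ind_H^{G(u)}\sigma$ is the set of characters extending $\sigma$. Hence the
condition of Corollary~\ref{cor-line} says that $\chi\in\overline C=C$.
\end{proof}

\begin{example}
When $\Prim A$ is not Hausdorff, one must allow $H\not\subset G_P$ in
\eqref{eq-limit}. Let $A$ consist of the $f\in C([0,1],M_2)$ with $f(0)$ diagonal,
and let $G=\mathbb Z/2$ act by conjugation by the flip matrix. Each point $t>0$
is fixed, and its evaluation extends to two representations $\rho_t^\pm$ of
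$A\rtimes G$. The two characters of $A$ at $0$ are exchanged. If $\sigma$ is one
of them and $P=\ker\sigma$, then $G_P$ is trivial. Nevertheless
$(G,\rho_t^\pm)\to(G,\Ind_{\{1\}}^G\sigma)$ as $t\to0$, and $G$ is the only limit
of these stabilizers.
\end{example}

\begin{remark}
Theorem~\ref{thm-main} fails without amenability, even when the orbit space is
$T_0$. Let $F$ be a free group of rank two, and let $N_n$ be a decreasing sequence
of normal subgroups of finite index with trivial intersection. Let $F$ act on the
one-point compactification of $\coprod_nF/N_n$, and let $E$ consist of the trivial
characters of the stabilizers $N_n$. The constant vectors in $\ell^2(F/N_n)$ show
that the kernel of the trivial character at $\infty$ is in $\overline{\Phi(E)}$.
But $E_\infty$ contains only the regular representation of $F$.
\end{remark}

\section{The induction conjecture}\label{sec-EHI}

In the terminology of \cite{EW}, a dynamical system $(A,G)$ has the
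\emph{Effros--Hahn induction property} if $\ker\Ind_{G_P}^G\rho$ is primitive
whenever $P\in\Prim A$ and $\rho$ is an irreducible representation of
$A\rtimes G_P$ with $\ker(\rho|_A)=P$. Echterhoff and Williams proved this in
several cases, including that of type~I algebras, and conjectured it for all
separable systems.

\begin{thm}\label{thm-EHI}
There is an action of a countable locally finite group on a unital AF algebra
which does not have the Effros--Hahn induction property.
\end{thm}

\begin{proof}
Let $C$ be the unitization of the compact operators on $\ell^2$, and put
$A=\bigotimes_{n\ge0}C$. For $S\subset\{0,1,2,\dots\}$, let $P_S$ be the kernel of
the map $A\to\bigotimes_{n\in S}C$ that applies the character of $C$ to the
factors outside $S$. An infinite tensor product of the identity representation of
$C$ is faithful and irreducible, so $P_S$ is primitive. Distinct sets give
distinct ideals. Put $P=P_{\{1,2,\dots\}}$, and let $\theta$ be an irreducible
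representation with kernel $P_{\{2,3,\dots\}}$.

The group $\Gamma$ of finitely supported permutations acts on $A$ by permuting the
factors. The stabilizer of $P$ in $\Gamma$ is the stabilizer $\Lambda$ of $0$. Let
$t$ be the transposition of $0$ and $1$. Then $t\notin\Lambda$, and
$\theta(t\cdot a)=\theta(a)$ for all $a\in A$. Let
\[
 N=\bigoplus_{\omega\in\Gamma/\langle t\rangle}\mathbb Z/2,
\]
with generators $z_\omega$. The locally finite group $G=N\rtimes\Gamma$ acts on
$A$ through $\Gamma$, and $G_P=N\rtimes\Lambda$.

For $g\in\Gamma$, let $\chi_g$ be the character of $N$ with $\chi_g(z_\omega)=-1$
exactly when $\omega=g\langle t\rangle$. The pair $(\theta,\chi_1)$ is a covariant
representation of $(A,N)$. Let $\rho$ and $L$ be the representations it induces on
$A\rtimes G_P$ and $A\rtimes G$, so that $L\cong\Ind_{G_P}^G\rho$. They act on
$\ell^2(\Lambda,\Hi_\theta)$ and $\ell^2(\Gamma,\Hi_\theta)$ by
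\[
 (a\xi)(g)=\theta(g^{-1}\cdot a)\xi(g),\qquad(z\xi)(g)=\chi_g(z)\xi(g),
\]
with $\Lambda$ and $\Gamma$ acting by left translation.

The characters $\chi_g$ for $g\in\Lambda$ are distinct. So an operator commuting
with $\rho$ is diagonal. Its entries are scalars because $\theta$ is irreducible,
and they are equal by translation invariance. Thus $\rho$ is irreducible. Also
\[
 \ker(\rho|_A)=\bigcap_{n\ge1}P_{\{1,2,\dots\}\setminus\{n\}}=P,
\]
because each finite tensor product in $A/P$ embeds in one of these quotients.

Put $p=\frac12(1-z_{\langle t\rangle})$. Then $L(p)$ is the projection onto
$\ell^2(\{1,t\})\otimes\Hi_\theta$. For $a\in A$, $z\in N$ and $g\in\Gamma$, the
compression of $L(azg)$ to this subspace is zero unless $g\in\{1,t\}$. On the
subspace, $a$ acts as $1\otimes\theta(a)$, the element $z$ acts as the scalar
$\chi_1(z)$, and $t$ acts as the flip. So the flip is a nonscalar central element
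of the corner $L(p)L(A\rtimes G)L(p)$. A corner of a primitive $\cs$-algebra has
trivial centre. Hence $\ker L$ is not primitive.
\end{proof}

\appendix

\section{Representations carried by one orbit}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem-orbit}]
Put $K=G(u)$, with left Haar measure $dk$ and modular function $\Delta_K$. Since
$G_u$ is $\sigma$-compact, the map $r:G_u\to[u]$ has a Borel section $c$ with
$c(u)=u$. So $(x,k)\mapsto c(x)k$ is a Borel isomorphism of $[u]\times K$ onto
$G_u$. The measure $\lambda_u$ is invariant under right translation by $K$. By
uniqueness of Haar measure, it has the form
$\Delta_K(k)^{-1}\,dk\,d\alpha(x)$ for a $\sigma$-finite measure $\alpha$
equivalent to $\alpha_u$.

(a) Write the elements of $G|_{[u]}$ as $(x,k,y)=c(x)kc(y)^{-1}$. Inversion and
left invariance give $d\lambda^x=dk\,d\alpha(y)$. Hence $\alpha\circ\lambda$ is
$d\alpha(x)\,dk\,d\alpha(y)$. It follows that $\alpha$ is quasi-invariant, with
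$\Delta(x,k,y)=\Delta_K(k)$.

(b) Realize $L_u$ on $L^2(X*\HH,\alpha)$. For $f\in\Gamma_c(G_u;\B)$ and
$v\in\Hi(u)$, put
\[
 U(f\otimes v)(x)=\int_K\pi(f(c(x)k))v\,\Delta_K(k)^{-1/2}\,dk .
\]
By \eqref{eq-ip}, the inner product of $f\otimes v$ and $f'\otimes w$ in the
induced representation is
\[
 \iiint\bigl(\pi(f(c(x)kt))v\mid\pi(f'(c(x)k))w\bigr)
 \Delta_K(t)^{-1/2}\Delta_K(k)^{-1}\,dt\,dk\,d\alpha(x).
\]
Replacing $t$ by $k^{-1}t$ turns this into
$(U(f\otimes v)\mid U(f'\otimes w))$. So $U$ is an isometry. For
$F\in\Gamma_c(G;\B)$,
\[
 (F*f)(c(x)k)=\iint F(x,t,y)f(c(y)t^{-1}k)\,dt\,d\alpha(y),
\]
and replacing $k$ by $tk$ gives $U((F*f)\otimes v)=L_u(F)U(f\otimes v)$.

Suppose that $h$ is orthogonal to the range of $U$. Multiplying $f$ by functions
in $C_c(G_u)$ shows that $(\pi(f(c(x)k))v\mid h(x))=0$ for almost every $(x,k)$.
Let $v$ run through a countable dense set, and let $f$ run through a countable
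family whose values are dense in each fibre. Then $h(x)$ is orthogonal to
$\pi(B(c(x)k))\Hi(u)$ for almost every $(x,k)$. Hence $h=0$ and $U$ is unitary.

(c) Let $\tau$ be a representation of $K$. Put
$\Hi(x)=B(c(x))\otimes_{A(u)}\Hi_\tau$ for $x\in[u]$, and $\Hi(x)=0$ otherwise.
The sections $x\mapsto f(c(x))\otimes v$ make this a Borel Hilbert bundle. Since
$\B$ is saturated, the formula $b'b''\otimes v\mapsto b'\otimes\tau(b'')v$, for
$b'\in B(c(x))$ and $b''\in B(k)$, defines a unitary from
$B(c(x)k)\otimes_{A(u)}\Hi_\tau$ onto $\Hi(x)$. For $b\in B(x,k,y)$, let $\pi(b)$
be left multiplication by $b$ followed by this unitary. Put $\pi=0$ off
$G|_{[u]}$. Then $\pi$ is multiplicative, and
\[
 \bigl(\pi(b)(b_1\otimes v)\mid b_2\otimes w\bigr)=\bigl(\tau(b_2^*bb_1)v\mid w\bigr).
\]
This formula shows that $\pi$ is Borel and preserves adjoints. Saturation gives
the density condition. Finally, $a\otimes v\mapsto\tau(a)v$ identifies $\pi|_K$
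with $\tau$.
\end{proof}

\end{document}
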